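\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\G}{\Gamma}\newcommand{\g}{\gamma}\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb R}\newcommand{\HH}{\mathbb H^{n+1}}
\newcommand{\bX}{\partial X}\newcommand{\oX}{\overline X}
\newcommand{\Cor}{\mathcal C}
\newenvironment{claim}[1]{\par\medskip\noindent{\bf #1}\ \it}{\par\medskip}
\newcommand{\step}[1]{\par\smallskip\noindent{\bf #1}\ }

\begin{document}
\title[Ratio mixing for groups of divergence type]{Ratio mixing and orbit equidistribution for groups of divergence type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Roblin's equidistribution theorem for the orbits of a discrete group in negative curvature requires a finite Bowen--Margulis--Sullivan measure. We treat groups of divergence type without this assumption. Their orbits equidistribute outside a set of radii of weighted density zero, and their geodesic flows are rationally weakly mixing. In $\HH$ no radii need be discarded when the critical exponent exceeds $n/2$, so every ergodic geodesic flow of constant negative curvature is ratio mixing. Each exponent in $(0,n/2]$ admits a counterexample.
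\end{abstract}
\maketitle

\section*{\S0 Introduction: Roblin's theorem}

Let $\G$ be a discrete group of isometries of a proper CAT($-1$) space, with critical exponent $\delta$ and non-arithmetic length spectrum. Let $N(R)$ count the points of the orbit $\G o$ within distance $R$ of $o$. T. Roblin showed in [Ro, Theorem 4.1.1] that if the Bowen--Margulis--Sullivan measure is finite, then $e^{-\delta R}N(R)$ has a positive limit and
\begin{equation*}\tag{$\star$}
\frac1{N(R)}\sum_{\g:\ d(x,\g y)\le R}D_{\g y}\otimes D_{\g^{-1}x}\ \longrightarrow\ \mu_x\otimes\mu_y\qquad\forall\ x,y.
\end{equation*}
Here $D$ denotes a point mass, $(\mu_x)$ is the Patterson density, and the convergence is weak.

For infinite measure, his theorem says only that $e^{-\delta R}N(R)\to0$. Yet both sides of ($\star$) make sense for every group of divergence type. This leaves a problem: does ($\star$) hold for these groups, and are their geodesic flows mixing in Hopf's ratio sense? Previous answers concern special families (see \S1).

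We show that the answer is always yes after deleting a small set of radii. In $\HH$, it is yes without deletions for all groups of exponent $\delta$ exactly when $\delta>n/2$.

The approach comes from Aaronson's paper [Aa] on infinite measure preserving transformations. There, times are weighted by the system's own return probabilities, and ratio limits are sought in the strong Ces\`aro sense. They are obtained by playing a one-sided estimate against a known mean. We do this with the weight $e^{-\delta R}N(R)$. The Markov structure of the examples in [Aa] is replaced by a rigidity property of measures on horospheres.

\subsection*{Organization of the paper}
The setting and earlier work are described in \S1, and \S2 lists the results. Rigidity is proved in \S3. In \S4 correlations of the flow are expressed as orbit sums. The general theorems follow in \S5. Large and small exponents in $\HH$ occupy \S6 and \S7, and \S8 comments on the scope of the results.

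\section*{\S1 Definitions and preliminaries}

\subsection*{Notation and standing assumptions}
Throughout, $X$ is a proper CAT($-1$) space, $\oX=X\cup\bX$, and $o\in X$. The group $\G$ of isometries is discrete, torsion-free and non-elementary. Put
$$\|\g\|:=d(o,\g o),\qquad N(R):=\#\{\g\in\G:\|\g\|\le R\},$$
and $\delta=\delta(\G):=\limsup_{R\to\infty}R^{-1}\log N(R)$. Unless we say otherwise:
\begin{itemize}
\item $\delta<\infty$ and $\G$ is of \emph{divergence type}, that is, $\sum_\g e^{-\delta\|\g\|}=\infty$;
\item the translation lengths of $\G$ generate a dense subgroup of $\R$.
\end{itemize}
The second condition is automatic in $\HH$, $n\ge1$ ([Ki]).

The function $\beta_z(x,y):=d(x,z)-d(y,z)$ extends continuously to $z\in\oX$. The Gromov product $(\cdot|\cdot)$ at $o$ extends continuously to $\oX\times\oX$, off the diagonal of $\bX$. For $x\in X$ and $a\in\bX$ we have $\beta_a(x,o)=d(o,x)-2(x|a)$.

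\subsection*{Patterson measure and horospheres}
The Patterson density satisfies $\g_*\mu_x=\mu_{\g x}$ and $d\mu_x=e^{-\delta\beta_a(x,o)}d\mu(a)$, where $\mu:=\mu_o$ is a probability on $\bX$. The \emph{shadow} $O_r(\g)$ is the set of $a\in\bX$ for which the ray $[o,a)$ meets the closed ball $B(\g o,r)$.

The group acts on the space of horospheres $\bX\times\R$ by
\begin{equation*}\tag{1.1}
g(a,t):=(ga,\ t+\beta_a(g^{-1}o,o)).
\end{equation*}
This action preserves $\lambda:=\mu\otimes\delta e^{\delta t}dt$. We quote three facts. The first two go back to Sullivan [Su] and are in [Ro, Chapter 1]. The third is in [Ro, Chapter 2]; see also [Ka].
\begin{itemize}
\item[(P1)] $\mu(O_r(\g))\le C_re^{-\delta\|\g\|}$ and $N(R)\le Ce^{\delta R}$. These bounds hold for any invariant conformal density, with its dimension in place of $\delta$, and do not need divergence.
\item[(P2)] $\mu$ has no atoms, and $\mu$-a.e.\ point lies, for some $r$, in $O_r(\g)$ for infinitely many $\g$.
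\item[(P3)] The action (1.1) is ergodic for $\lambda$.
\end{itemize}

\subsection*{The weight}
Set
$$u(R):=e^{-\delta R}N(R),\qquad A(T):=\int_0^Tu(R)\,dR.$$
By (P1), $u$ is bounded, and by divergence $A(T)\to\infty$. Hence $A(T+s)\sim A(T)$ for each $s$. Following [Aa, \S3], call $E\subset[0,\infty)$ \emph{$u$-small} if $\int_{E\cap[0,T]}u=o(A(T))$.

\subsection*{Orbit measures}
On $Y:=\oX\times\oX\times\R$, with coordinates $(a,b,t)$, consider
$$\nu_R:=e^{-\delta R}\sum_{\g\in\G}D_{(\g o,\ \g^{-1}o,\ \|\g\|-R)},\qquad \Lambda:=\mu\otimes\mu\otimes\delta e^{\delta t}dt.$$
Thus $\nu_R(t\le s)=e^{\delta s}u(R+s)$ and $\Lambda(t\le s)=e^{\delta s}$.

A \emph{test function} is a bounded Borel function on $Y$ which vanishes for large $t$ and is continuous at $\Lambda$-a.e.\ point. Suppose that $\sigma_k\to c\Lambda$ vaguely and that
\begin{equation*}\tag{1.2}
\lim_{L\to\infty}\limsup_{k\to\infty}\sigma_k(t\le-L)=0.
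\end{equation*}
Then $\sigma_k(F)\to c\Lambda(F)$ for every test function $F$, by the portmanteau theorem.

\subsection*{Ratio mixing}
Let $SX$ be the space of unit speed geodesics $v:\R\to X$, with the geodesic flow $(g_R)$. We use the coordinates $v=(\xi,\eta,s)$, where $\xi=v(-\infty)$, $\eta=v(+\infty)$ and $s=\beta_\eta(o,v(0))$. The Bowen--Margulis--Sullivan measure
$$dm=e^{2\delta(\xi|\eta)}d\mu(\xi)\,d\mu(\eta)\,ds$$
descends to a flow invariant measure on $\G\backslash SX$, also denoted $m$. For functions on this quotient write
$$\Cor_R(\phi,\psi):=\int\phi\cdot\psi\circ g_R\,dm.$$

The flow is \emph{ratio mixing} (Hopf [Ho], Krickeberg [Kr]) if there is a function $b>0$ with $\Cor_R(\phi,\psi)/b(R)\to m(\phi)m(\psi)$ for all $\phi,\psi\in C_c$. This is also called local mixing. We shall obtain it in the form
\begin{equation*}\tag{$\diamond$}
\frac{\Cor_R(\phi,\psi)}{\delta u(R)}\ \longrightarrow\ m(\phi)m(\psi)\qquad\forall\ \phi,\psi\in C_c(\G\backslash SX).
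\end{equation*}
\emph{Rational weak mixing} [Aa] asks instead for strong Ces\`aro convergence, and allows measurable functions. Its flow version is (2.2) below.

\subsection*{Known cases}
For finite $m$, mixing is due to Babillot [Ba] and Roblin [Ro].

Abelian covers are treated by Pollicott and Sharp [PS] (counting) and by Oh and Pan [OP] (local mixing). Aaronson and Nakada [AN] prove rational weak mixing for $\mathbb Z$- and $\mathbb Z^2$-covers of compact hyperbolic surfaces. Vidotto [Vi] handles certain groups with cusps, and Melbourne and Terhesiu [MT] handle certain suspension flows, in both cases assuming regular variation. Boulanger [Bo] estimates $N$ for some Kleinian groups by means of the heat kernel.

Without such extra structure, the closest result we know is rational ergodicity (Aaronson and Sullivan [AS]). It controls time averages of $\Cor_R$, but not the oscillation of $\Cor_R$.

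\section*{\S2 Results}

\begin{claim}{Proposition 0 (rigidity).}
{\rm(i)} The only $\G$-invariant Radon measure on $\bX\times\R$ which projects to $\delta e^{\delta t}dt$ on $\R$ is $\lambda$.

{\rm(ii)} Let $\sigma$ be a Radon measure on $\bX\times\bX\times\R$, symmetric in $a,b$ and invariant under the action {\rm(1.1)} on $(a,t)$. If its $(a,t)$-marginal is at most $\lambda$, then $\sigma$ is a multiple of $\Lambda$.
\end{claim}

\begin{claim}{Theorem A (equidistribution in density).}
{\rm(i)} For every test function $F$,
\begin{equation*}\tag{2.1}
\int_0^T|\nu_R(F)-u(R)\Lambda(F)|\,dR=o(A(T)).
\end{equation*}

{\rm(ii)} The geodesic flow is rationally weakly mixing: for all bounded, measurable $\phi,\psi$ of compact support,
\begin{equation*}\tag{2.2}
\int_0^T|\Cor_R(\phi,\psi)-\delta u(R)m(\phi)m(\psi)|\,dR=o(A(T)).
\end{equation*}

{\rm(iii)} There is a $u$-small set $E$ such that {\rm($\star$)} and {\rm($\diamond$)} hold as $R\to\infty$, $R\notin E$.
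\end{claim}

The good radii can be recognized from $N$ alone. The models for this are Orey's criterion [Or] and [Aa, Theorem 8.1] for Markov chains.

\begin{claim}{Theorem B (criterion).}
For a sequence $R_k\to\infty$, the following are equivalent:

{\rm(i)} $N(R_k+s)/N(R_k)\to e^{\delta s}$ for every $s\in\R$;

{\rm(ii)} $\nu_{R_k}(F)/u(R_k)\to\Lambda(F)$ for every test function $F$.

\noindent They imply {\rm($\star$)} and {\rm($\diamond$)} along $(R_k)$.
\end{claim}

\begin{claim}{Theorem C (large exponents).}
Let $X=\HH$ and $\delta>n/2$. Whether or not $\G$ is of divergence type, $N(R+s)/N(R)\to e^{\delta s}$ for every $s$. If it is of divergence type, then {\rm($\star$)} and {\rm($\diamond$)} hold as $R\to\infty$.
\end{claim}

\begin{claim}{Theorem D (small exponents).}
For every $n\ge1$ and $0<\delta\le n/2$, there is a group of isometries of $\HH$, of divergence type and exponent $\delta$, with
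$$\limsup_{R\to\infty}\frac{N(R+1)}{N(R)}=\infty.$$
For this group {\rm($\star$)} fails, and the geodesic flow is not ratio mixing.
\end{claim}

\begin{claim}{Corollary E (hyperbolic manifolds).}
{\rm(i)} If the geodesic flow of a complete hyperbolic manifold is ergodic for the Liouville measure, then it is ratio mixing for that measure.

{\rm(ii)} If $X=\HH$ and $\G$ is of divergence type with $\delta>n/2$, then
$$\frac1{N(R)}\sum_{c}\int_c\phi\ \longrightarrow\ m(\phi)\qquad\forall\ \phi\in C_c(\G\backslash SX),$$
where $c$ runs over the primitive periodic orbits of length at most $R$.
\end{claim}

\section*{\S3 Proof of proposition 0}

The one-sided estimate is the following variant of Sullivan's shadow lemma.

\begin{claim}{Lemma 3.1.}
Let $\nu$ be a $\G$-invariant Radon measure on $\bX\times\R$ which projects to $\delta e^{\delta t}dt$. Then $\nu(Z\times\R)>0$ for every Borel set $Z$ with $\mu(Z)=1$.
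\end{claim}

\begin{proof}
No point of $\bX$ is fixed by $\G$. By compactness there are $\e>0$ and a finite set $\G_0\subset\G$ such that every $B\subset\bX$ of visual diameter at most $\e$ is disjoint from $gB$ for some $g\in\G_0$. Let $L_0:=1+\max_{\G_0}\|g\|$. For such a Borel set $B$, the element $g$ maps $B\times[t-1,t]$ into $B^c\times[t-L_0,t+L_0]$. Therefore
\begin{equation*}\tag{3.1}
2\nu(B^c\times[t-L_0,t+L_0])\ \ge\ \nu(\bX\times[t-1,t])=(1-e^{-\delta})e^{\delta t}.
\end{equation*}

Let $Q_r$ be the set of points lying in $O_r(\g)$ for infinitely many $\g$. Fix $r$ so large that $\mu(Q_r)>0$, using (P2), and that the complement of $\g^{-1}O_r(\g)$ has diameter at most $\e$ for every $\g$. On $\g^{-1}O_r(\g)$ we have
$$\|\g\|-2r\le\beta_b(\g^{-1}o,o)\le\|\g\|.$$
Apply (3.1) with $B^c=\g^{-1}O_r(\g)$ and $t=-\|\g\|$, and then act by $\g$. With $L:=L_0+2r$, this and (P1) give
\begin{equation*}\tag{3.2}
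\nu(O_r(\g)\times[-L,L])\ \ge\ c\,e^{-\delta\|\g\|}\ \ge\ c'\mu(O_{6r}(\g)).
\end{equation*}

Suppose that $\|\g\|\le\|\g'\|$ and that $O_r(\g)$ meets $O_r(\g')$. Then $O_r(\g')\subset O_{6r}(\g)$. Indeed, two rays from $o$ which end in $O_r(\g')$ are within $4r$ of each other at time $\|\g'\|$, hence also at time $\|\g\|$. A ray ending in $O_r(\g)$ is within $2r$ of $\g o$ at that time.

Now let $U\subset\bX$ be open. The shadows $O_r(\g)$ contained in $U$ cover $U\cap Q_r$. Going through them in order of increasing $\|\g\|$, keep each one which misses those already kept. The corresponding shadows $O_{6r}(\g)$ cover $U\cap Q_r$, so (3.2) gives
$$\nu(U\times[-L,L])\ge c'\mu(U\cap Q_r).$$
By outer regularity this holds for all Borel sets $U$. Take $U=Z$.
\end{proof}

\step{Proof of (i).}
Let $\nu$ be as in lemma 3.1. Choose a $\G$-invariant, $\mu$-null Borel set $W$ which carries the $\mu$-singular parts of all the measures $\nu(\cdot\times[-L,L])$, $L\in\mathbb N$. Let $\nu_1$ and $\nu_2$ be the restrictions of $\nu$ to $W^c\times\R$ and $W\times\R$. Both are invariant.

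Convolve $\nu_1$ in $t$ with a non-negative function in $C_c(\R)$. The result is absolutely continuous with respect to $\lambda$. It is also invariant, since (1.1) commutes with translations in $t$. By (P3) it is a multiple of $\lambda$. Using an approximate identity we get $\nu_1=c\lambda$, with $0\le c\le1$.

Consequently $\nu_2$ projects to $(1-c)\delta e^{\delta t}dt$. If $c<1$, lemma 3.1 applies to $\nu_2/(1-c)$ and gives $\nu_2(W^c\times\R)>0$, which is false. So $c=1$ and $\nu=\lambda$.\qed

\step{Proof of (ii).}
For Borel $B\subset\bX$, the $(a,t)$-marginal of $1_B(b)\sigma$ is invariant and at most $\lambda$. By (P3) it equals $\kappa(B)\lambda$ for a constant $\kappa(B)$. Then $\kappa$ is a finite measure and $\sigma=\mu\otimes\kappa\otimes\delta e^{\delta t}dt$. By symmetry, $\kappa$ is a multiple of $\mu$.\qed

\section*{\S4 Correlations as orbit sums}

The computation below underlies the counting method of Margulis and Roblin. We need a version whose error term is relative to $u$.

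Every $\phi\in C_c(\G\backslash SX)$ has the form $\sum_\g\Phi\circ\g$ with $\Phi\in C_c(SX)$, and then $m(\phi)=m(\Phi)$. If $\psi$ comes from $\Psi$ in the same way, then
$$\Cor_R(\phi,\psi)=\sum_{\g}I_\g(R),\qquad I_\g(R):=\int_{SX}\Phi(v)\Psi(\g^{-1}g_Rv)\,dm(v).$$
Write $K_r:=\{v\in SX:d(o,v(0))\le r\}$.

\begin{claim}{Lemma 4.1.}
Let $\Phi,\Psi$ be bounded Borel functions vanishing off $K_r$.

{\rm(i)} $I_\g(R)=0$ unless $|\,\|\g\|-R\,|\le2r$, and $|I_\g(R)|\le Ce^{-\delta R}$ with $C$ independent of $\g$ and $R$.

{\rm(ii)} If $\Phi,\Psi$ are continuous, there is $F\in C_c(Y)$ with $\Lambda(F)=\delta m(\Phi)m(\Psi)$ and
$$\Cor_R(\phi,\psi)=\nu_R(F)+o(u(R+2r+1)).$$

{\rm(iii)} For large $r$ there are continuous $\Phi,\Psi\ge0$ and $c>0$ such that $\Cor_R(\phi,\psi)\ge ce^{-\delta R}(N(R+1)-N(R))$ for all large $R$.
\end{claim}

\begin{proof}
Write $v=(\xi,\g\eta,s)$. Then $\g^{-1}g_Rv=(\g^{-1}\xi,\eta,s')$, where
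$$s'=s+R-\|\g\|+2(\g^{-1}o|\eta).$$
Also $d\mu(\g\eta)=e^{-\delta\|\g\|+2\delta(\g^{-1}o|\eta)}d\mu(\eta)$. Thus $e^{\delta R}I_\g(R)$ is the integral, with respect to $d\mu(\xi)d\mu(\eta)ds$, of
\begin{equation*}\tag{4.1}
e^{\delta(R-\|\g\|)}\,e^{2\delta(\xi|\g\eta)}\,e^{2\delta(\g^{-1}o|\eta)}\,\Phi(\xi,\g\eta,s)\,\Psi(\g^{-1}\xi,\eta,s').
\end{equation*}
Where this is non-zero we have $|\,\|\g\|-R\,|\le2r$, $|s|,|s'|\le r$ and $(\xi|\g\eta)\le r$. It follows that $(\g^{-1}o|\eta)\le2r$ there. So (4.1) is uniformly bounded, which proves (i).

For (ii), define continuous functions, vanishing for $|s|>r$, by
\begin{align*}
\Phi^+(a,s)&:=\int\Phi(\xi,a,s)\,e^{2\delta(\xi|a)}d\mu(\xi),\\
\Psi^-(b,s)&:=\int\Psi(b,\eta,2(b|\eta)-s)\,e^{2\delta(b|\eta)}d\mu(\eta).
\end{align*}
On $\bX\times\bX\times\R$ put
$$F(a,b,t):=e^{-\delta t}\int\Phi^+(a,s)\Psi^-(b,t-s)\,ds,$$
and extend $F$ continuously to $Y$ with support in $\{|t|\le2r+1\}$. By Fubini's theorem, $\Lambda(F)=\delta m(\Phi)m(\Psi)$.

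Suppose that $R_k\to\infty$, $\g_ko\to a$, $\g_k^{-1}o\to b$ and $\|\g_k\|-R_k\to t$. For $\xi\ne a$ and $\eta\ne b$ we have $\g_k\eta\to a$ and $\g_k^{-1}\xi\to b$. As $\mu$ has no atoms, bounded convergence in (4.1) gives $e^{\delta R_k}I_{\g_k}(R_k)\to F(a,b,t)$. By compactness,
\begin{equation*}\tag{4.2}
\sup_\g\big|e^{\delta R}I_\g(R)-F(\g o,\g^{-1}o,\|\g\|-R)\big|\underset{R\to\infty}\longrightarrow0.
\end{equation*}
At most $N(R+2r+1)$ of these differences are non-zero. Summing them proves (ii).

For (iii), take $\Phi=\Psi\ge0$ equal to $1$ on a large compact set. Then $F>0$ on $\bX\times\bX\times[0,1]$. Apply (4.2) to the terms with $R<\|\g\|\le R+1$ and discard the others.
\end{proof}

The next estimate is the rational ergodicity inequality of [Su], [AS].

\begin{claim}{Lemma 4.2.}
Let $K$ be the image of $K_r$ in $\G\backslash SX$. For large $T$,
$$\int_K\Big(\int_0^T1_K\circ g_t\,dt\Big)^2dm\le CA(T)^2.$$
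\end{claim}

\begin{proof}
For $s,t\ge0$,
$$m(K\cap g_{-t}K\cap g_{-t-s}K)\le\sum_{\g_1,\g_2}m(K_r\cap g_{-t}\g_1K_r\cap g_{-t-s}\g_1\g_2K_r).$$
A non-zero term has $\|\g_1\|\le t+2r$ and $\|\g_2\|\le s+2r$. By lemma 4.1(i) it is at most $Ce^{-\delta(t+s)}$. So the sum is at most $C'u(t+2r)u(s+2r)$. Integrate over $s,t\in[0,T]$.
\end{proof}

\section*{\S5 Proofs of theorems A and B}

\begin{claim}{Lemma 5.1.}
Let $w_k$ be finite measures on $[0,\infty)$ with $w_k([0,L])\to0$ for every $L$. Suppose that $\sigma_k:=\int\nu_R\,dw_k(R)$ converges vaguely to a Radon measure $\sigma$. Then $\sigma$ is carried by $\bX\times\bX\times\R$, is symmetric in $a,b$, and is invariant under {\rm(1.1)}.

If $\sigma$ projects to $\delta e^{\delta t}dt$, then $\sigma=\Lambda$.
\end{claim}

\begin{proof}
Each $\nu_R$ is symmetric, by the substitution $\g\mapsto\g^{-1}$. A compact subset of $X\times\oX\times\R$ is charged by $\nu_R$ only for bounded $R$. This gives the first two assertions.

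Fix $g\in\G$. Formula (1.1) defines a homeomorphism of $\oX\times\R$, and so one of $Y$ which leaves $b$ unchanged. The substitution $\g\mapsto g\g$ moves the coordinates $(\g o,\|\g\|-R)$ by exactly this map. It moves $\g^{-1}o$ a distance $\|g\|$ in $X$, and so a distance tending to zero in $\oX$ as $\|\g\|\to\infty$. Hence for $F\in C_c(Y)$ there is a compact set $Y_0$ with
$$|\nu_R(F\circ g)-\nu_R(F)|\le\e(R)\nu_R(Y_0),$$
where $\e(R)$ is bounded and tends to $0$. Integrating against $w_k$ gives $\sigma(F\circ g)=\sigma(F)$.

In the last assertion, proposition 0(i) identifies the $(a,t)$-marginal as $\lambda$. Proposition 0(ii) then gives $\sigma=\Lambda$.
\end{proof}

\step{Proof of theorem B.}
Put $\sigma_k:=\nu_{R_k}/u(R_k)$, so that $\sigma_k(t\le s)=N(R_k+s)/N(R_k)$. Testing with $1_{[t\le s]}$ shows that (ii) implies (i).

Under (i), the sequence $(\sigma_k)$ is vaguely precompact and satisfies (1.2). Each of its limits projects to $\delta e^{\delta t}dt$, and so equals $\Lambda$ by lemma 5.1. This is (ii).

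Assume these conditions. Then $u(R_k+s)\sim u(R_k)$ for each $s$, and ($\diamond$) follows from lemma 4.1(ii). For ($\star$), let $f\ge0$ be continuous on $\oX\times\oX$. As $\|\g\|\to\infty$,
\begin{gather*}
d(x,\g y)=\|\g\|+\beta_{\g o}(x,o)+\beta_{\g^{-1}o}(y,o)+o(1),\\
f(\g y,\g^{-1}x)=f(\g o,\g^{-1}o)+o(1).
\end{gather*}
So the integral of $f$ against the left side of ($\star$) lies, up to $o(1)$, between $\sigma_k(F_-)$ and $\sigma_k(F_+)$, where
$$F_\pm:=f(a,b)\,1_{[t+\beta_a(x,o)+\beta_b(y,o)\le\pm\e]}.$$
Since $\Lambda(F_\pm)=e^{\pm\delta\e}\int f\,d\mu_x\,d\mu_y$, we may let $\e\to0$.\qed

\step{Proof of theorem A(i).}
We first find the mean. Let $\overline\nu_T:=A(T)^{-1}\int_0^T\nu_R\,dR$. Then
$$\overline\nu_T(t\le s)=\frac{e^{\delta s}}{A(T)}\int_0^Tu(R+s)\,dR\ \longrightarrow\ e^{\delta s}.$$
By lemma 5.1, $\overline\nu_T\to\Lambda$ vaguely.

Suppose that (2.1) fails for a real test function $F$. Separate the radii according to the sign of $\nu_R(F)-u(R)\Lambda(F)$. This gives $\e>0$, $T_k\to\infty$ and Borel sets $E_k\subset[0,T_k]$ such that
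\begin{equation*}\tag{5.1}
|\sigma_k(F)-\sigma_k(t\le0)\Lambda(F)|\ge\e,\qquad\text{where }\ \sigma_k:=\frac1{A(T_k)}\int_{E_k}\nu_R\,dR.
\end{equation*}

We have the one-sided bound $\sigma_k\le\overline\nu_{T_k}$. So (1.2) holds, and along a subsequence $\sigma_k\to\sigma\le\Lambda$. By lemma 5.1 and proposition 0(ii), $\sigma=c\Lambda$ for some $c$. Then $\sigma_k(F)\to c\Lambda(F)$ and $\sigma_k(t\le0)\to c$, contradicting (5.1).\qed

\step{Proof of theorem A(ii).}
For $\phi,\psi\in C_c$, (2.2) follows from (2.1) and lemma 4.1(ii).

For bounded measurable $\phi,\psi$ vanishing off $K$, lemma 4.2 and the Cauchy--Schwarz inequality give
$$\int_0^T|\Cor_R(\phi,\psi)|\,dR\le CA(T)\|\phi\|_2\|\psi\|_\infty.$$
Reversal of geodesics preserves $m$ and $K$, so the same holds with $\phi$ and $\psi$ exchanged on the right. Now approximate $\phi$ and $\psi$ in $L^2$ by uniformly bounded continuous functions supported in a slightly larger $K$.\qed

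\step{Proof of theorem A(iii).}
Enumerate $\mathbb Q=\{s_j:j\ge1\}$ and set
$$\Delta(R):=\sum_j2^{-j}\min\Big\{1,\Big|\frac{u(R+s_j)}{u(R)}-1\Big|\Big\}.$$
By (2.1) for the functions $1_{[t\le s_j]}$, we have $\int_0^Tu\Delta=o(A(T))$. Choose a positive, non-increasing function $\theta\to0$ with $\int_0^Tu\Delta\le\theta(T)^2A(T)$ for all $T>0$. Put $E:=\{R:\Delta(R)>\theta(R)\}$.

By Markov's inequality $\int_{E\cap[0,T]}u\le\theta(T)A(T)$, so $E$ is $u$-small. Any sequence $R_k\to\infty$ outside $E$ satisfies condition (i) of theorem B for rational $s$. It does so for all $s$ because $N$ is monotone. Apply theorem B.\qed

\section*{\S6 Proofs of theorem C and corollary E}

We use the spectral approach to counting (see [LP], [Bo]). No spectral gap is needed, since we only want ratios.

\step{Proof of theorem C.}
The spherical functions of $\HH$ are
$$\varphi_z(r)=\int_{S^n}(\cosh r-\sinh r\cos\vartheta)^{z-n}d\omega=\varphi_{n-z}(r),$$
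where $\omega$ is the uniform probability and $\vartheta$ is the polar angle. The positive definite ones have parameters in $\Sigma:=[n/2,n]\cup(n/2+i\R)$.

For real $z$, $\varphi_z(r)$ is convex in $z$ and symmetric about $n/2$. Hence $|\varphi_z|\le\varphi_{z_1}$ whenever $n/2\le\operatorname{Re}z\le z_1$. For $z\in(n/2,n]$,
$$e^{(n-z)r}\varphi_z(r)=\int\big(\sin^2\tfrac\vartheta2+e^{-2r}\cos^2\tfrac\vartheta2\big)^{z-n}d\omega$$
increases, as $r\to\infty$, to a finite, positive limit which is continuous in $z$. The convergence is locally uniform by Dini's theorem. Consequently
\begin{equation*}\tag{6.1}
h_R(z):=\int_{B(o,R)}\varphi_z(d(o,x))\,dx\ \sim\ c(z)e^{zR}
\end{equation*}
locally uniformly on $(n/2,n]$, with $c$ positive and continuous.

Let $f\ge0$ be continuous and supported in $B(o,\e)$, with $\int f=1$. Set
$$H(R):=\sum_{\g}\iint f(x)f(y)1_{[d(x,\g y)\le R]}\,dx\,dy.$$
Then
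\begin{equation*}\tag{6.2}
N(R-2\e)\le H(R)\le N(R+2\e).
\end{equation*}
Regard $\sum_\g f\circ\g$ as a vector of $L^2(\G\backslash\operatorname{Isom}\HH)$, fixed by the stabilizer of $o$. Its diagonal matrix coefficient is radial and positive definite, and the integral of this coefficient over $B(o,R)$ is $H(R)$. By the Bochner--Godement theorem [Wo, Chapter 9], such a function is an integral of positive definite spherical functions. So there is a finite positive measure $\varpi$ on $\Sigma$ with
$$H(R)=\int h_R(z)\,d\varpi(z).$$

Let $z^*$ be the supremum of $\operatorname{Re}z$ on the support of $\varpi$. For $z_1\in(n/2,n]$, the set $\{\operatorname{Re}z\le z_1\}$ contributes $O(e^{z_1R})$ to $H(R)$. Since $\delta>n/2$, (6.2) forces $z^*>n/2$. Now (6.1) gives $R^{-1}\log H(R)\to z^*$, whence $z^*=\delta$.

Thus for each small $\eta>0$, the interval $[\delta-\eta,\delta]$ contributes $(1+o(1))H(R)$. By (6.1), all limit points of $H(R+s)/H(R)$ lie between $e^{(\delta-\eta)s}$ and $e^{\delta s}$. So this ratio tends to $e^{\delta s}$.

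By (6.2), the limit points of $N(R+s)/N(R)$ lie between $e^{\delta(s-4\e)}$ and $e^{\delta(s+4\e)}$. Let $\e\to0$. The last assertion now follows from theorem B.\qed

\step{Proof of corollary E.}
(i) By the Hopf--Tsuji--Sullivan theorem ([Su], [Ro, Chapter 1]), ergodicity means that $\sum_\g e^{-n\|\g\|}=\infty$. In that case $\delta=n$ and $m$ is a multiple of the Liouville measure. Apply theorem C.

(ii) We argue as in [Ro, Chapter 5]. Write $\phi=\sum_\g\Phi\circ\g$ with $\Phi\ge0$ supported in $K_r$, and put $\overline\Phi(\xi,\eta):=\int\Phi(\xi,\eta,s)\,ds$. The sum in question is $\sum\overline\Phi(\g^-,\g^+)$, taken over primitive hyperbolic $\g$ with translation length $\tau(\g)\le R$. Here $\g^\pm$ are the fixed points of $\g$.

Only axes meeting $B(o,r)$ contribute. Including proper powers therefore adds $O(R\,N(R/2+2r))$. This is $o(N(R))$, since $N(R)=e^{(\delta+o(1))R}$ by theorem C.

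Let $\|\g\|\to\infty$ and $(\g o,\g^{-1}o)\to(a,b)$. If $a\ne b$, then eventually $\g$ is hyperbolic, $(\g^+,\g^-)\to(a,b)$, and $\|\g\|-\tau(\g)\to2(a|b)$. If $a=b$, then eventually $\g$ has no axis meeting $B(o,r)$. Extend $\overline\Phi$ to a non-negative continuous function on $\oX\times\oX$ vanishing near the diagonal of $\bX$. Up to $o(1)$, the normalized sum lies between the values of $\nu_R/u(R)$ on
$$F_\pm:=\overline\Phi(b,a)\,1_{[t\le2(a|b)\pm\e]}.$$
These values tend to $\Lambda(F_\pm)=e^{\pm\delta\e}m(\phi)$. Let $\e\to0$.\qed

\section*{\S7 Reflection group examples: proof of theorem D}

Dyson's renewal sequence, in the version of [Aa, Proposition 8.4], is built by repeatedly adding a distant atom to a defective lifetime distribution. Here the defective distribution is a group of exponent less than $\delta$. The atom is a large family of reflections with equal displacement.

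\subsection*{Configurations}
Use the ball model, with $o=0$. For $p\in S^n$ and $0<\rho<1$, let $D(p,\rho)$ be the closed Euclidean ball with radius $\rho$ and centre $\sqrt{1+\rho^2}\,p$. It lies within distance $2\rho$ of $p$. Its boundary meets $X$ in a hyperbolic hyperplane, called its \emph{wall}. The reflection $j$ in this wall satisfies
$$e^{\|j\|}\asymp\rho^{-2},\qquad |j'(\xi)|=\rho^2\,\big|\xi-\sqrt{1+\rho^2}\,p\big|^{-2}.$$

A \emph{configuration} is a finite family of at least three disjoint balls of this kind. Their reflections generate a convex cocompact group $G$, which is a free product of groups of order two. We use the notation $N_G$ and $\delta(G)$ for these groups too. The region bounded by the walls is the Dirichlet domain at $o$. Such a group is of divergence type ([Su]).

For $\g\ne1$, the point $\g^{-1}o$ lies in one of the balls. Since $|\g'(\xi)|=(1-|\g^{-1}o|^2)/|\xi-\g^{-1}o|^2$, we get
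\begin{equation*}\tag{7.1}
|\g'(\xi)|\asymp e^{-\|\g\|}\qquad(\g\in G),
\end{equation*}
uniformly for $\xi\in S^n$ at a definite distance from the balls.

\begin{claim}{Lemma 7.1.}
Let $0<\delta\le n/2$ and $M>0$. Any configuration with $\delta(G)<\delta$ can be enlarged to one, with group $G'$, such that:

{\rm(a)} $\delta(G')<\delta$ and $\sum_{\g\in G'}e^{-\delta\|\g\|}>M$;

{\rm(b)} all the new reflections have the same displacement $\ell>M$;

{\rm(c)} there are more than $M\,N_G(\ell)$ new reflections.
\end{claim}

\begin{proof}
Fix $s_0,s$ with $\delta(G)<s_0<s<\delta$. Choose closed caps $B\subset\operatorname{int}B'$ in $S^n$, with $B'$ disjoint from the given balls, and a point $\xi_0\in B'\setminus B$. Constants below do not depend on $\e$ or $\rho$.

For small $\e$, let $P$ be a maximal $\e$-separated subset of $B$. For $p\in P$ and $\e\le t\le1$, the number of points of $P$ within $t$ of $p$ is $\asymp(t/\e)^n$. Since $2s<n$, it follows that $\#P\asymp\e^{-n}$ and
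\begin{equation*}\tag{7.2}
\sum_{q\in P\setminus\{p\}}|p-q|^{-2s}\le C\e^{-n},\qquad\sum_{q\in P\setminus\{p\}}|p-q|^{-n}\ge c\,\e^{-n}\log\frac1\e.
\end{equation*}

For $0<\rho\le\e/10$, adjoin the balls $D(q,\rho)$, $q\in P$, with reflections $j_q$. Call the resulting group $G_\rho$. By (7.1), $\delta(G_\rho)$ is the exponent of convergence of $\sum_{G_\rho}|\g'(\xi_0)|^z$. For $\xi\in S^n$ we have
\begin{itemize}
\item $|j_q'(\xi)|\asymp\rho^2|p-q|^{-2}$ if $\xi\in D(p,\rho)$ and $p\ne q$;
\item $|j_q'(\xi)|\asymp\rho^2$ if $\xi$ lies in an old ball or $\xi=\xi_0$.
\end{itemize}

\step{Upper bound.}
At any of these points $\xi$, the sum of $|j_q'(\xi)|^s$ over those $q$ with $\xi\notin D(q,\rho)$ is at most $C\rho^{2s}\e^{-n}$. By (7.1), $\sum_{w\in G}|w'(\xi)|^s\le C$ on $B'$.

Write the elements of $G_\rho$ in reduced form $w_0j_{q_1}w_1\cdots j_{q_k}w_k$, with $w_i\in G$ possibly trivial. Apply the factors to $\xi_0$ from right to left. Each $w_i$ acts on a point of $B'$. Each $j_q$ acts on $\xi_0$ or on a point of a ball other than its own. The chain rule gives
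$$\sum_{\g\in G_\rho}|\g'(\xi_0)|^s\le C\sum_{k\ge0}\big(C^2\rho^{2s}\e^{-n}\big)^k.$$
So there is $c_0>0$ such that
\begin{equation*}\tag{7.3}
\rho^{2s}\e^{-n}\le c_0\quad\Longrightarrow\quad\delta(G_\rho)\le s.
\end{equation*}

\step{Lower bound.}
Take $\rho=\e/10$ with $\e$ small. By (7.2), $\sum_{q\ne p}|j_q'(\xi)|^{n/2}\ge1$ for $\xi\in D(p,\rho)\cap S^n$. So the sum of $|\g'(\xi_0)|^{n/2}$ over reduced words of length $k$ in the new reflections does not decrease with $k\ge1$. Thus $\delta(G_{\e/10})\ge n/2\ge\delta$.

\step{Continuity.}
Fix $\e$. There is $\theta<1$ such that, for all $\rho\le\e/10$, each generator has derivative at most $\theta$ at $\xi_0$ and on the caps cut out by the other balls. Here the new caps may be taken at their largest size.

Recall that $|j\xi-j\eta|^2=|j'(\xi)||j'(\eta)||\xi-\eta|^2$. So the images of $\xi_0$ under reduced words depend equicontinuously on $\rho$. For a word of length $k$, $\log|\g'(\xi_0)|$ is a sum of $k$ terms, each at most $\log\theta$. As $\rho\to\rho_0>0$, it differs from its value at $\rho_0$ by a factor $1+o(1)$, uniformly in the word. Hence $\delta(G_\rho)$ is continuous in $\rho$.

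\step{Choice of $\rho$.}
By the three preceding steps, there is a least $\rho^*$ with $\delta(G_{\rho^*})=\delta$. As $G_{\rho^*}$ is of divergence type, finitely many of its words contribute more than $M$ to $\sum e^{-\delta\|\g\|}$. For $\rho$ slightly below $\rho^*$ they still do, and $s<\delta(G_\rho)<\delta$. Take $G'=G_\rho$, so that (a) holds.

Let $\ell$ be the common value of $\|j_q\|$. By (7.3),
$$\#P\asymp\e^{-n}>c_0\rho^{-2s}\asymp e^{s\ell},$$
whereas $N_G(\ell)\le Ce^{s_0\ell}$. Since $\ell\to\infty$ as $\e\to0$, (b) and (c) hold for small $\e$.
\end{proof}

\subsection*{The group}
Three sufficiently small balls at fixed, distinct positions give a group $G_0$ with $\delta(G_0)<\delta$. Apply lemma 7.1 repeatedly, with $M\ge k$ at the $k$-th step. This gives groups $G_k$ and increasing displacements $\ell_k\to\infty$. Let $G_\infty:=\bigcup_kG_k$.

If $\g\in G_k\setminus G_{k-1}$, the segment $[o,\g o]$ crosses a $G_k$-translate of a new wall. New walls are faces of the Dirichlet domain, so all their points are at distance at least $\ell_k/2$ from $G_ko$. Therefore $\|\g\|\ge\ell_k$. It follows that $G_\infty$ is discrete and, by (c), that
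\begin{equation*}\tag{7.4}
N_{G_\infty}(\ell_k)>k\,N_{G_{k-1}}(\ell_k)\ge k\,N_{G_\infty}(\ell_k-1).
\end{equation*}

A weak limit of the Patterson measures of the $G_k$ is a $G_\infty$-invariant conformal density of dimension $\lim\delta(G_k)\le\delta$. By (P1), $\delta(G_\infty)\le\delta$. By (a), $\sum_{G_\infty}e^{-\delta\|\g\|}=\infty$. So $G_\infty$ has exponent $\delta$ and is of divergence type.

Let $\G$ be its orientation preserving subgroup. It is torsion-free, since elements of order two in $G_\infty$ are reflections and there is no other torsion. For some $L$,
$$N_\G(R)\le N_{G_\infty}(R)\le2N_\G(R+L).$$
Thus $\G$ also has exponent $\delta$ and is of divergence type. By (7.4), $N_\G(\ell_k+L)/N_\G(\ell_k-1)\to\infty$. Hence $N(R+1)/N(R)$ is unbounded as $R\to\infty$.

\subsection*{Failure of equidistribution and of mixing}
Let $x_1,\dots,x_J$ be a $1$-net in the sphere of radius $2$ about $o$. For $R\ge3$, each point of $B(o,R+1)$ is within $R$ of some $x_i$. So ($\star$) for the pairs $(x_i,o)$ would give $N(R+1)=O(N(R))$. Therefore ($\star$) fails.

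Suppose that the flow were ratio mixing, with any normalization $b$. Take $\phi,\psi$ and $r$ from lemma 4.1(iii). Applying the definition to $\psi$ and to $\psi\circ g_{-2r}$ gives $\Cor_R(\phi,\psi)\sim\Cor_{R-2r}(\phi,\psi)$. By parts (iii) and (i) of that lemma, for large $R$,
$$ce^{-\delta R}(N(R+1)-N(R))\le2\,\Cor_{R-2r}(\phi,\psi)\le Ce^{-\delta R}N(R).$$
This again bounds $N(R+1)/N(R)$, a contradiction. Theorem D is proved.\qed

\section*{\S8 Closing remarks}

The threshold $n/2$ appears in two unrelated ways above. In \S6 it is the point beyond which spherical functions no longer oscillate. In \S7 it reflects the fact that there is room for about $e^{n\ell/2}$ disjoint half-spaces at distance $\ell/2$ from $o$.

The theorems express the normalization in terms of $N$, and do not compute $N$. For particular families, its asymptotics are supplied by the works cited in \S1.

For groups of convergence type we prove only the first assertion of theorem C. Our equidistribution arguments rest on (P2) and (P3), which are not available for these groups.

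\end{document}
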